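\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}{Claim}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hom}{\mathcal{H}}
\newcommand{\Tr}{\mathbf{Tr}}
\newcommand{\ana}{\mathbf{\Sigma}^1_1}
\newcommand{\coana}{\mathbf{\Pi}^1_1}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\cat}{{}^\frown}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\subqed}{\hfill\rule{4pt}{4pt}\par\medskip}

\begin{document}

\title{The Complexity of Conformal Welding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A homeomorphism of the circle is a conformal welding if it matches up the Riemann maps of the two sides of some Jordan curve. A compact set is removable if every homeomorphism of the sphere which is conformal off the set is a M\"obius map. We find the descriptive complexity of these properties. The conformal weldings form a complete analytic set. The removable Jordan curves form a complete coanalytic set, and so do the homeomorphisms whose welding problem has exactly one solution. In particular these sets are not Borel, which answers questions of Bishop. Thus neither existence nor uniqueness in the welding problem has a characterization simpler than its definition.

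Primary 30C35, 54H05; Secondary 03E15, 30C62.

Analytic set, conformal welding, ill-founded trees, Jordan curve, removable set, type problem, $\coana$-complete, $\ana$-complete.
\end{abstract}

\section*{Introduction}

In \cite{hard} Bishop proved that the {\it conformally removable} compact subsets of the plane do not form a Borel set. He asked whether the removable Jordan curves do, and whether the {\it conformal weldings} do. A conformal welding is a circle homeomorphism $g^{-1}\circ f$, where $f$ and $g$ are Riemann maps of the two sides of a Jordan curve, and the curve is removable exactly when its welding determines $f$ and $g$ up to a M\"obius map. So the two questions concern uniqueness and existence in the welding problem. We know of no earlier answer to either. In this paper we answer both in the negative, and find the exact complexity in each case.

Many homeomorphisms are known to be weldings. The quasisymmetric ones are \cite{pfl}, and at the opposite extreme so are the log-singular ones \cite{koebe}. Indeed every orientation preserving homeomorphism of the circle is a composition of two weldings \cite{rod}. But Oikawa \cite{oik} showed that not all are weldings, and the problem of characterizing those that are has resisted solution. As for removability, the proof in \cite{hard} rests on the fact, see \cite{geh}, that for compact $E \subseteq [0,1]$ the product $E\times[0,1]$ is removable if and only if $E$ is countable. When $E$ is infinite this product lies on no Jordan curve, so other examples are needed here.

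There is a natural obstruction to being a welding, which goes back to \cite{oik}. Take a curve in the unit disk both of whose ends spiral out to the unit circle. Its two sides still define a homeomorphism of the circle. This is a welding precisely when the disk can be mapped onto the whole plane by a homeomorphism conformal off the spiral, see Lemma~\ref{type}, and for a smooth spiral Liouville's theorem forbids that. The spiral fails to close up in the way that a topologist's sine curve fails to be an arc.

To switch the obstruction on and off we borrow the method of Espinoza, Gartside, Kovan-Bakan and Mamatelashvili \cite{sac}, which refines one of Ajtai and Becker (\cite{kech} 37.11). They build sine curves out of tiles, one for each node of a tree, with children accumulating on the limit set of their parent, and repeat this structure along one more sine curve. The result is arc connected just when the tree has an infinite branch. We do the same along the spiral, with tiles suited to conformal maps. Each of our tiles has finite length, so countably many of them leave the spiral rigid. An infinite branch, however, adds a set which lets us stretch annuli as much as we please, and then the spiral can be closed up.

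The paper has five sections. Section~1 fixes notation, quotes the classical theorems used, and shows how to thread a curve through a totally disconnected set. In Section~2 we make the tiles, and in Section~3 we assemble them according to a tree. Section~4 treats spirals and their homeomorphisms. The last section begins with the notions needed from descriptive set theory. We then prove that the weldings are $\ana$-complete (Theorem~\ref{main}), and that the removable curves and the uniquely solvable homeomorphisms are $\coana$-complete (Theorem~\ref{unique}). We end with some open problems.

\section{Preliminaries}

Write $\D$ for the open unit disk, $\T$ for its boundary and $\D^*=\Sph\setminus\cl{\D}$. {\it Conformal} means injective and meromorphic. {\it Length} is one-dimensional Hausdorff measure.

Let $\mathrm{Homeo}^+(\T)$ be the group of orientation preserving homeomorphisms of $\T$, with the uniform topology. A {\it solution} for $h\in\mathrm{Homeo}^+(\T)$ is a pair of continuous injections $f:\cl{\D}\to\Sph$ and $g:\cl{\D^*}\to\Sph$, conformal on $\D$ and $\D^*$, such that $f(\D)\cap g(\D^*)=\emptyset$ and $f=g\circ h$ on $\T$. Then $f(\D)$ and $g(\D^*)$ are the two sides of the Jordan curve $f(\T)$. We call $h$ a {\it welding} if it has a solution. It is {\it uniquely solvable} if, in addition, any two solutions differ by composition with one M\"obius map. A compact set is {\it removable} if every homeomorphism of $\Sph$ conformal off it is a M\"obius map.

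Let $d$ be the chordal metric, and let $\Hom$ be the group of orientation preserving homeomorphisms of $\Sph$ fixing $\infty$. The metric
\[\rho(F,G)=\sup_z d(F(z),G(z))+\sup_z d(F^{-1}(z),G^{-1}(z))\]
on $\Hom$ is complete and induces the uniform topology. Spaces of non-empty compact sets carry the Hausdorff metric.

Besides standard function theory and plane topology we use four theorems.

\begin{description}
\item[Besicovitch \cite{bes}.] A continuous function on an open set $U\subseteq\C$ which is holomorphic off a relatively closed set of $\sigma$-finite length is holomorphic on $U$. In particular, compact sets of $\sigma$-finite length are removable.

\item[Measurable Riemann mapping (\cite{aim} Section 5.3).] Every measurable $\mu$ with $\|\mu\|_\infty<1$ is the Beltrami coefficient of a unique quasiconformal homeomorphism of $\Sph$ fixing $0,1,\infty$. If $\sup_n\|\mu_n\|_\infty<1$ and $\mu_n\to0$ in measure, the corresponding homeomorphisms tend uniformly to the identity.

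\item[Rad\'o (\cite{pom} Theorem 2.11).] Let $\varphi_n\to\varphi$ uniformly, where these are parametrizations of Jordan curves in $\C$ surrounding a point $a$. Let $f_n$ and $f$ be the Riemann maps of their insides, taking $0$ to $a$ with positive derivative. Then $f_n\to f$ uniformly on $\cl{\D}$. By compactness it follows that $f_n^{-1}\circ\varphi_n\to f^{-1}\circ\varphi$ uniformly.

\item[Beurling (\cite{gm} Section III.9).] If $\Omega\subseteq\C$ is a Jordan domain, $a\in\Omega$, and $E\subseteq\partial\Omega$ is an arc, then the harmonic measure $\omega(a,E,\Omega)$ is at most an absolute constant times $(\operatorname{diam}E/\operatorname{dist}(a,E))^{1/2}$.
\end{description}

Recall that a totally disconnected compact set in the plane is covered by the interiors of finitely many disjoint closed Jordan disks of arbitrarily small diameter, which may be taken polygonal or smooth (\cite{moise} Chapter 13). The next lemma is the usual proof that such a set lies on an arc, run for all its closed subsets at once.

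\begin{lemma}[Threading]\label{thread}
Let $A\subseteq\C$ be a bounded domain, $K\subseteq A$ compact and totally disconnected, and $\sigma$ an arc in $A$. There is a continuous map $L\mapsto\Theta_L$, from the non-empty compact subsets of $K$ into $\Hom$, such that $\Theta_L$ is the identity off a compact subset of $A$, is locally Lipschitz off $\Theta_L^{-1}(L)$, and satisfies $L\subseteq\Theta_L(\sigma)$.
\end{lemma}

\begin{proof}
Take finite families $\mathcal{D}_0,\mathcal{D}_1,\ldots$ of disjoint closed polygonal disks in $A$, with mesh tending to zero, such that the interiors of each family cover $K$, and each disk of $\mathcal{D}_{n+1}$ is interior to a disk of $\mathcal{D}_n$. For each of these disks $D$ choose a polygonal disk $Q_D\subseteq A$ whose interior meets $\sigma$. Do this so that the $Q_D$ have the same pattern of inclusions and disjointness as the $D$, and their mesh also tends to zero.

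Two ordered families of equally many disjoint polygonal disks in a domain are matched by a piecewise linear homeomorphism with compact support in the domain. So there are piecewise linear $\theta_n\in\Hom$ with $\theta_n(Q_D)=D$ for $D\in\mathcal{D}_n$, where $\theta_0$ has compact support in $A$, and $\theta_{n+1}=\theta_n$ off $\bigcup_{D\in\mathcal{D}_n}Q_D$.

Given $L$, call $D$ {\it live} if it meets $L$. Put $\theta^L_0=\theta_0$. Let $\theta^L_{n+1}$ equal $\theta_{n+1}$ on $Q_D$ for live $D\in\mathcal{D}_n$, and equal $\theta^L_n$ elsewhere. By induction $\theta^L_n$ is a piecewise linear homeomorphism agreeing with $\theta_n$ on these $Q_D$. For $m>n$ the maps $\theta_m^L$ and $\theta_n^L$ differ only on these $Q_D$, and both take $Q_D$ onto $D$. Hence $\theta^L_n$ converges in $\rho$, uniformly in $L$, to some $\Theta_L$. Each $D\cap K$ is clopen in $K$, so $\theta_n^L$ is a locally constant function of $L$, and $\Theta_L$ is a continuous one.

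Finally, the set $\bigcap_n\bigcup\{Q_D: D\in\mathcal{D}_n \text{ live}\}$ is contained in $\sigma$ and is carried by $\Theta_L$ onto $L$. Near any other point $\Theta_L$ equals some $\theta^L_n$.
\end{proof}

\section{Tiles}

In this section we show that any diffeomorphism can be approximated by maps which are conformal outside arbitrarily small neighborhoods of one fixed totally disconnected set of finite length. Approximation by maps conformal off thin sets is also behind Bishop's flexible curves \cite{flex}. The point here is that the set is chosen before the neighborhood.

A {\it tile} in a closed round disk $B$ is a pair $(C,M)$ where (i) $C$ is a non-empty totally disconnected compact subset of a circle interior to $B$, and (ii) $M:B\setminus C\to B$ is a $2$-quasiconformal embedding which is the identity near $\partial B$. The {\it area} of the tile is the area of $M(B\setminus C)$. Ahlfors and Beurling \cite{ab} found that a subset of a circle whose complement in the circle has small capacity can be opened up conformally. We need the following form of this.

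\begin{lemma}\label{tile}
Every closed round disk has tiles of arbitrarily small area.
\end{lemma}

\begin{proof}
Fix $0<\delta<1$, and let $B=\{|z|\le 1+3\delta\}$. We find a tile in $B$ of area at most $\pi\left((1+3\delta)^2-1+\delta+\delta^2\right)$. Scaling, and letting $\delta\to0$, then gives the lemma. Put $a=\log(1/\delta)$, and let $N\ge a$ be large. For a probability measure $\mu$ on $\T$ write $U^\mu(z)=-\int\log|z-\zeta|\,d\mu(\zeta)$.

Let $\lambda$ be a probability measure on $\T$ with a dense set of atoms, and let $G=\{\zeta\in\T:U^\lambda(\zeta)>N\}$. This set is open and dense in $\T$. It is not all of $\T$, since $U^\lambda$ has mean zero there. So $C=\T\setminus G$ satisfies (i).

Take a finite union $P\subseteq G$ of non-degenerate closed arcs. Let $\nu$ be its equilibrium measure and $E$ the energy of $\nu$. Then $U^\nu$ is continuous, $U^\nu\le E$ everywhere, and $U^\nu=E$ on $P$ (\cite{gm} Chapter III). Hence
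\[E\ge\int U^\nu d\lambda=\int U^\lambda d\nu\ge N .\]
Put $\kappa=a/E\le1$, and for $z\in\D$ define
\[\psi(z)=-\kappa\int\log(1-z\bar\zeta)\,d\nu(\zeta)=\kappa\sum_{n\ge1}\frac{\hat\nu(n)}{n}z^n,\qquad s(z)=z\,e^{\psi(z)-a}.\]
Since $\operatorname{Re}\psi=\kappa U^\nu$, we have $|s|<1$ on $\D$, and $|s(z)|\to1$ as $z$ approaches $P$. Also
\[\operatorname{Re}\frac{zs'(z)}{s(z)}=1+\kappa\int\operatorname{Re}\frac{z\bar\zeta}{1-z\bar\zeta}\,d\nu(\zeta)\ge1-\frac{\kappa}{2}>0,\]
so $s$ is starlike, and therefore injective. Extend $s$ by reflection to $\D\cup P^\circ\cup\D^*$, where $P^\circ$ is the interior of $P$ in $\T$. The extension is an open map which is injective on $\D\cup\D^*$ and takes $P^\circ$ into $\T$, so it is injective.

Let $m=\delta s$. For $|z|>1$ the reflection formula reads $m(z)=z\,\cl{\exp(-\psi(1/\bar z))}$. Write $e^{-\psi(z)}=1+\sum_{n\ge1}c_nz^n$. We have $|e^{-\psi}|\le2^\kappa\le2$. Also $\sum_n r^n|\hat\nu(n)|^2/n=\int U^\nu(r\zeta)\,d\nu(\zeta)\le E$ for $r<1$. So comparing Dirichlet integrals gives
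\[\sum_{n\ge1}n|c_n|^2\le4\kappa^2\sum_{n\ge1}\frac{|\hat\nu(n)|^2}{n}\le4\kappa^2E\le\frac{4a^2}{N}.\]
Thus $|m|\le\delta$ on $\D\cup P^\circ$, while on $\D^*$ we have $|m(z)|\le2|z|$ and
\begin{equation}\label{coef}
m(z)=z+\sum_{n\ge0}b_nz^{-n},\qquad\sum_{n\ge0}(n+1)|b_n|^2\le\frac{4a^2}{N}.
\end{equation}
Now let $P^\circ$ increase to $G$. By the theorems of Montel and Hurwitz, a subsequence of these maps converges to a conformal map on $\Sph\setminus C$, again called $m$. It satisfies (\ref{coef}), and $|m|\le\delta$ on $\cl{\D}\setminus C$.

Fix a smooth function $\beta$ equal to $1$ for $|z|\le1+\delta$ and to $0$ for $|z|\ge1+2\delta$. Put $M(z)=z+\beta(z)(m(z)-z)$. By (\ref{coef}), as $N\to\infty$ the function $m(z)-z$ tends to $0$ in $C^1$ on $\{|z|\ge1+\delta/2\}$. So for large $N$ the map $M$ takes $\{|z|\ge1+\delta\}$ diffeomorphically and $2$-quasiconformally onto the closed outside of the Jordan curve $J=m(\{|z|=1+\delta\})$. On the rest of its domain $M$ equals $m$, and has values inside $J$, because the injection $m$ already maps $\{|z|>1+\delta\}$ onto the outside of $J$. Hence $(C,M)$ is a tile in $B$.

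The set $Z=\Sph\setminus m(\D^*)$ lies inside $J$, and so in $B$. By the area theorem its area is $\pi(1-\sum n|b_n|^2)$, which is at least $\pi(1-\delta)$ for large $N$. The image of $M$ meets $Z$ only within $\{|w|\le\delta\}$. The required bound follows.
\end{proof}

\begin{prop}\label{step}
Let $V\subseteq\C$ be non-empty, bounded and open, and let $F\in\Hom$ be a diffeomorphism conformal off a compact subset of $V$. Let $Z$ be a compact set of area zero, and $\varepsilon>0$. Then there is a non-empty totally disconnected compact set $S\subseteq V\setminus Z$, of finite length, with the following property.

For every open $V'\supseteq S$ there is a diffeomorphism $F'\in\Hom$, conformal off a compact subset of $V'$, with $\rho(F,F')<\varepsilon$.
\end{prop}

\begin{proof}
By Vitali's covering theorem, for each $n$ there are finitely many disjoint closed round disks in $V\setminus Z$, of diameter less than $1/n$, covering all of $V$ but a set of area less than $1/n$. Place a tile in each, with total area less than $1/n$. Let $S_n$ be the union of the compact sets of these tiles. Let $M_n$ be the embedding of $\Sph\setminus S_n$ given by the tiles in the disks and by the identity elsewhere. It moves points less than $1/n$, and $M_n(V\setminus S_n)$ has area less than $2/n$.

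The embeddings $G_n=F\circ M_n$ are quasiconformal with a constant independent of $n$. Each is conformal near every point outside $V$, and the area of $G_n(V\setminus S_n)$ tends to zero. So the Beltrami coefficients of the $G_n^{-1}$, extended by zero, are uniformly bounded below $1$ and tend to $0$ in measure. Let $\Phi_n$ be the homeomorphisms with these coefficients fixing $0,1,\infty$. Then $f_n=\Phi_n\circ G_n$ is conformal on $\Sph\setminus S_n$, fixes $\infty$, and $\sup d(f_n,F)\to0$.

Choose $\delta>0$ so that $d(F(\cl{V}),\infty)>2\delta$, and so that every $F'\in\Hom$ with $\sup d(F,F')\le3\delta$ has $\rho(F,F')<\varepsilon$. Fix $n$ with $S_n\ne\emptyset$ and $\sup d(f_n,F)<\delta$, and put $S=S_n$, $f=f_n$.

Given $V'$, cover $S$ by the interiors of finitely many disjoint closed smooth Jordan disks $D_i\subseteq V\cap V'$, with each $F(D_i)$ of chordal diameter less than $\delta$. The map $f$ embeds the connected surface $\Sph\setminus\bigcup_i\operatorname{int}D_i$ smoothly in $\Sph$, and fixes $\infty$. The complement of the image consists of the bounded Jordan domains $B_i$ with boundaries $f(\partial D_i)$. So this embedding extends to a diffeomorphism $F'$ with $F'(D_i)=\cl{B_i}$, and $F'$ is conformal off $\bigcup_iD_i$. The curve $f(\partial D_i)$ lies in a chordal ball of radius $2\delta$ centered in $F(D_i)$. This ball omits $\infty$, so it contains $B_i$. Hence $\sup d(F,F')\le3\delta$.
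\end{proof}

\section{Trees}

In this section we place one set from Proposition~\ref{step} at each node of a tree. As in \cite{sac}, the children of a node accumulate only on their parent, so without an infinite branch taking the closure adds nothing.

Let $\N=\{1,2,\ldots\}$. For $t\in\N^{<\N}$ write $|t|$ for its length, $\|t\|$ for the sum of its entries, and $t\cat n$ for $t$ followed by $n$. A {\it tree} is a non-empty subset of $\N^{<\N}$ closed under initial segments. The trees form a compact subspace $\Tr$ of $\{0,1\}^{\N^{<\N}}$. An {\it infinite branch} of $\tau$ is a $z\in\N^\N$ all of whose initial segments $z\rest k$ are in $\tau$.

\begin{theorem}\label{code}
Let $V$ and $F$ be as in Proposition~\ref{step}, and let $\varepsilon>0$. There are a totally disconnected compact set $K\subseteq V$, of Hausdorff dimension at most one, and a continuous map $\tau\mapsto K_\tau$ from $\Tr$ to the non-empty compact subsets of $K$, such that:
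\begin{enumerate}
\item[(1)] if $\tau$ has no infinite branch then $K_\tau$ has $\sigma$-finite length;
\item[(2)] if $\tau$ has an infinite branch then some $F_\tau\in\Hom$ with $\rho(F,F_\tau)<\varepsilon$ is conformal off $K_\tau$.
\end{enumerate}
\end{theorem}

\begin{proof}
For each $t\in\N^{<\N}$ we choose a diffeomorphism $F_t\in\Hom$, a compact set $S_t$, and an open set $W_t\supseteq S_t$ with closure in $V$, so that:
\begin{enumerate}
\item[(a)] $S_t$ is given by Proposition~\ref{step} for $F_t$, with error $2^{-|t|-1}\varepsilon$;
\item[(b)] the sets $\cl{W_{t\cat n}}$, for $n\in\N$, are disjoint subsets of $W_t\setminus S_t$, and every point of $\cl{W_{t\cat n}}$ is within $2^{-n-|t|}$ of $S_t$;
\item[(c)] the components of $\cl{W_t}$ have diameter at most $2^{-|t|}$, and $\cl{W_t}$ is covered by disks whose diameters $d_i$ satisfy $\sum_i d_i^{\,1+1/(|t|+1)}\le2^{-|t|-\|t\|}$;
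\item[(d)] $F_{t\cat n}$ is conformal off $W_t$, and $\rho(F_t,F_{t\cat n})<2^{-|t|-1}\varepsilon$.
\end{enumerate}
Since $S_t$ is totally disconnected and of finite length, it has arbitrarily small neighborhoods satisfying (c).

Start with $F_{()}=F$, and apply Proposition~\ref{step} in $V$ to get $S_{()}$. Then choose $W_{()}$. Once $t$ is dealt with, treat its children in the order $n=1,2,\ldots$. Take an open $V'\supseteq S_t$, contained in $W_t$ and in the $2^{-n-|t|}$-neighborhood of $S_t$, which misses $\cl{W_{t\cat j}}$ for all $j<n$. By (a) there is $F_{t\cat n}$, conformal off a compact subset of $V'$, satisfying (d). Apply Proposition~\ref{step} to $F_{t\cat n}$ and $V'$, with $Z=S_t$, to get $S_{t\cat n}$. Choose $W_{t\cat n}$ satisfying (c), with closure in $V'\setminus S_t$. This completes the construction.

For a tree $\tau$ and $t\in\tau$, let $K^t_\tau$ be the closure of the union of the $S_s$ with $s\in\tau$ extending $t$ or equal to it. Note that $K_\tau^t\subseteq\cl{W_t}$. Put $K_\tau=K_\tau^{()}$, and let $K$ be this set for the full tree $\N^{<\N}$. By (b),
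\begin{equation}\label{split}
K^t_\tau=S_t\cup\bigcup\{K_\tau^{t\cat n}:t\cat n\in\tau\},
\end{equation}
and each $K_\tau^{t\cat n}$ is clopen in $K_\tau^t$. For $z\in\N^\N$ put $L_z=\bigcap_k\cl{W_{z\rest k}}$. Applying (\ref{split}) repeatedly, each point of $K_\tau$ lies either in $S_t$ for some $t\in\tau$, or in $L_z$ for some infinite branch $z$ of $\tau$. This proves (1).

Suppose $z$ is an infinite branch of $\tau$. By (b) each point of $L_z$ is within $2^{-k}$ of $S_{z\rest k}$ for every $k$, so $L_z\subseteq K_\tau$. By (d) the maps $F_{z\rest k}$ converge in $\rho$ to some $F_\tau\in\Hom$ with $\rho(F,F_\tau)<\varepsilon$. For $j>k$ the map $F_{z\rest j}$ is conformal off $\cl{W_{z\rest k}}$, and hence so is $F_\tau$. Thus $F_\tau$ is conformal off $L_z$, which proves (2).

Next take $\tau$ to be the full tree. By (\ref{split}), a non-degenerate continuum in $K^t_\tau$ lies in some $K^{t\cat n}_\tau$, as it can not lie in $S_t$. So a non-degenerate continuum in $K$ would lie in sets $\cl{W_t}$ with $|t|$ arbitrarily large, contrary to (c). Hence $K$ is totally disconnected. For each $k$ the set $K\setminus\bigcup_tS_t$ is contained in $\bigcup_{|t|=k}\cl{W_t}$. By (c) it is therefore covered by disks with $\sum d_i^{\,1+1/(k+1)}\le2^{-k}$. It follows that $K$ has dimension at most one.

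For continuity, let $\tau_N$ be the finite tree of sequences whose length and entries are at most $N$. By (b), if $s\notin\tau_N$ and $t$ is its longest initial segment in $\tau_N$, then $S_s$ lies within $2^{-N}$ of $S_t$. So $K_\tau$ is within Hausdorff distance $2^{-N}$ of $\bigcup\{S_t:t\in\tau\cap\tau_N\}$, and the latter set is a locally constant function of $\tau$.
\end{proof}

\section{Spirals}

In this section we turn spirals into homeomorphisms of the circle, and determine when these are weldings.

Let $\chi$ be the homeomorphism of $\D$ given by $\chi(re^{i\theta})=r\exp\left(i\theta+i/(1-r)\right)$. The image $\gamma$ of the diameter $(-1,1)$ is a locally rectifiable double spiral. Let $\Omega^+$ and $\Omega^-$ be the images of the upper and lower open half disks, and let $a^\pm=\chi(\pm i/2)$.

For $j\ge1$ put $r_j=1-1/(\pi j)$, and let $C_j$ be the real segment $[r_j,r_{j+1}]$. The arc $\chi^{-1}(C_j)$ makes half a turn about $0$, from $(-1)^jr_j$ to $(-1)^{j+1}r_{j+1}$. Let $I_j$ be the closed real interval between these two points. Then $C_j$ is a crosscut of $\Omega^+$ for odd $j$, and of $\Omega^-$ for even $j$. It cuts off a Jordan domain $\Omega_j$, bounded by $C_j\cup\chi(I_j)$, which contains $a^+$ or $a^-$ respectively. These domains increase to $\Omega^+$ and $\Omega^-$.

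For $k\ge1$ let $A_k=\{r_{3k}<|z|<r_{3k+1}\}$. Call a homeomorphism $\Theta$ of $\D$ {\it admissible} if it is the identity off $\bigcup_kA_k$. Such a map fixes $a^\pm$, and fixes $C_j$ pointwise whenever $3$ does not divide $j$. Give the admissible maps the topology of locally uniform convergence.

\begin{lemma}\label{homeo}
Let $\Theta$ be admissible. There are unique homeomorphisms
\[f^+:\cl{\D}\setminus\{1\}\to\Theta(\Omega^+\cup\gamma),\qquad f^-:\cl{\D^*}\setminus\{1\}\to\Theta(\Omega^-\cup\gamma),\]
conformal on $\D$ and $\D^*$, with $f^+(0)=a^+$ and $f^-(\infty)=a^-$. The map $h_\Theta$ given by $(f^-)^{-1}\circ f^+$ on $\T\setminus\{1\}$, and by $h_\Theta(1)=1$, is in $\mathrm{Homeo}^+(\T)$ and depends continuously on $\Theta$.
\end{lemma}

\begin{proof}
We work with $\Omega^+$, and with odd $j$ not divisible by $3$. The other side is treated in the same way using even $j$. Put $p=\Theta\circ\chi$, and let $f^+:\D\to\Theta(\Omega^+)$ be a Riemann map with $f^+(0)=a^+$.

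The preimage of $C_j$ is a crosscut of $\D$ with distinct endpoints (\cite{pom} Proposition 2.14). So the preimage of $\Theta(\Omega_j)$ is a Jordan domain, and by Carath\'eodory's theorem $f^+$ extends to a homeomorphism between the closures of these two domains. Letting $j\to\infty$, we see that $f^+$ extends to a homeomorphism of $\D\cup J$ onto $\Theta(\Omega^+\cup\gamma)$, for some open arc $J$ of $\T$.

We have $\operatorname{diam}C_j\le1/j^2$ and $\operatorname{dist}(a^+,C_j)\ge r_1-1/2>0$. So by Beurling's estimate
\begin{equation}\label{beur}
\omega(a^+,p(I_j),\Theta(\Omega_j))\ge1-c/j,
\end{equation}
where $c$ does not depend on $\Theta$ or $j$. Harmonic measure increases with the domain, so $J$ has full length and omits just one point. Exactly one rotation of the variable makes this point $1$.

For $-1<s<1$ let $u^\pm(s)=\omega(a^\pm,p((-1,s]),\Theta(\Omega^\pm))$. As $s$ increases, $\Theta(\Omega^+)$ lies to the left of $p(s)$ and $\Theta(\Omega^-)$ to the right. Hence $(f^\pm)^{-1}(p(s))=\exp(2\pi iu^\pm(s))$, and both $u^+$ and $u^-$ extend to increasing homeomorphisms of $[-1,1]$ onto $[0,1]$. In the angular coordinate $h_\Theta$ is $u^-\circ(u^+)^{-1}$, so it belongs to $\mathrm{Homeo}^+(\T)$.

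Fix $s$, take $j$ with $s$ interior to $I_j$, and let $v_j=\omega(a^+,p(I_j\cap(-1,s]),\Theta(\Omega_j))$. By Rad\'o's theorem $v_j$ is a continuous function of $\Theta$. Apply monotonicity of harmonic measure to both parts of $p(I_j)$, and use (\ref{beur}), to get $v_j\le u^+(s)\le v_j+c/j$. So $u^+(s)$ is a continuous function of $\Theta$, and likewise $u^-(s)$. If increasing homeomorphisms between compact intervals converge pointwise to a homeomorphism, then they and their inverses converge uniformly. Thus $h_\Theta$ is continuous in $\Theta$.
\end{proof}

\begin{lemma}\label{type}
For admissible $\Theta$, the following are equivalent:
\begin{enumerate}
\item[(1)] $h_\Theta$ is a welding;
\item[(2)] some homeomorphism of $\D$ onto $\C$ is conformal off $\Theta(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)\Rightarrow(2)$: let $(f,g)$ be a solution for $h_\Theta$. Composing with a M\"obius map, we may suppose $f(1)=g(1)=\infty$. Define $\Phi=f\circ(f^+)^{-1}$ on $\Theta(\Omega^+\cup\gamma)$, and $\Phi=g\circ(f^-)^{-1}$ on $\Theta(\Omega^-\cup\gamma)$. The definitions agree on $\Theta(\gamma)$ because $f=g\circ h_\Theta$. So $\Phi$ is a continuous bijection of $\D$ onto $\C$, hence a homeomorphism, and it is conformal off $\Theta(\gamma)$.

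$(2)\Rightarrow(1)$: let $\Phi$ be such a homeomorphism. The maps $f^\pm$ are homeomorphisms onto relatively closed subsets of $\D$, so $\Phi\circ f^+$ and $\Phi\circ f^-$ both tend to $\infty$ at $1$. Extended by this value, they form a solution for $h_\Theta$.
\end{proof}

\section{Complexity}

The definition of a welding asks for the existence of a pair of maps, and so has one existential quantifier over an uncountable Polish space. The definition of removability has one universal quantifier of this kind. A criterion such as quasisymmetry, on the other hand, can be stated using only countable quantifiers, and so defines a Borel set. In this section we prove that the uncountable quantifiers can not be removed.

Our terminology follows \cite{kech}. A subset of a Polish space is {\it analytic}, or $\ana$, if it is the projection of a Borel subset of a product with another Polish space. It is {\it coanalytic}, or $\coana$, if its complement is analytic. An analytic set is {\it $\ana$-complete} if every analytic subset of $\N^\N$ is its preimage under some continuous map, and {\it $\coana$-complete} is defined likewise. A $\ana$-complete set is not coanalytic, and a $\coana$-complete set is not analytic. So neither is Borel. The set $\mathbf{IF}$ of trees with an infinite branch is $\ana$-complete (\cite{kech} 27.1). Hence an analytic set is complete as soon as $\mathbf{IF}$ is a continuous preimage of it.

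Let $\mathbf{Sol}$ be the set of all $(h,f,g)$ in $\mathrm{Homeo}^+(\T)\times C(\cl{\D},\Sph)\times C(\cl{\D^*},\Sph)$ such that $(f,g)$ is a solution for $h$. Injectivity of $f$ and $g$, and disjointness of $f(\D)$ from $g(\D^*)$, are $G_\delta$ conditions. Among injective maps the remaining conditions are closed. So $\mathbf{Sol}$ is Borel.

\begin{theorem}\label{main}
The conformal weldings form a $\ana$-complete subset of $\mathrm{Homeo}^+(\T)$.
\end{theorem}

\begin{proof}
The set of weldings is the projection of $\mathbf{Sol}$, so it is analytic. We construct a continuous map $\tau\mapsto h_\tau$ such that $h_\tau$ is a welding if and only if $\tau\in\mathbf{IF}$.

For each $k$ choose a radial diffeomorphism $F^k\in\Hom$ which is $z\mapsto z$ on a neighborhood of $\{|z|\le r_{3k}\}$, and $z\mapsto3z$ on a neighborhood of $\{|z|\ge r_{3k+1}\}$. It is conformal off a compact subset of $A_k$. The annulus $F^k(A_k)$ contains $R=\{1\le|w|\le2\}$. Take $\varepsilon_k>0$ so small that, whenever $\rho(F^k,F')<\varepsilon_k$, the annulus $F'(A_k)$ contains $R$, and $R$ separates its boundary components.

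Apply Theorem~\ref{code} to $A_k$, $F^k$ and $\varepsilon_k$, to get sets $K^k_\tau\subseteq K^k\subseteq A_k$. Apply the Threading Lemma to $A_k$, $K^k$ and an arc of $\gamma\cap A_k$. Let $\Theta_\tau$ be the admissible homeomorphism which, on each $A_k$, is the threading map for the set $K^k_\tau$. Put
\[\gamma_\tau=\Theta_\tau(\gamma),\qquad E_\tau=\bigcup_kK^k_\tau,\qquad h_\tau=h_{\Theta_\tau}.\]
Note that $E_\tau$ is closed in $\D$, and $E_\tau\subseteq\gamma_\tau$.

\begin{claim}
If $\tau$ has an infinite branch then $h_\tau$ is a welding.
\end{claim}

\noindent\textit{Proof: } For each $k$, Theorem~\ref{code} gives $F^k_\tau\in\Hom$, conformal off $K^k_\tau$, with $\rho(F^k,F^k_\tau)<\varepsilon_k$. Put a new complex structure on $\D$, taking as charts the identity on $\D\setminus E_\tau$ and $F^k_\tau$ on $A_k$. The transition maps are conformal, so this is a non-compact simply connected Riemann surface. By the uniformization theorem there is an isomorphism $\Phi$ from it onto either $\D$ or $\C$.

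In the new structure each $A_k$ has modulus at least that of $R$. These annuli are disjoint, and each separates $\{|z|\le r_1\}$ from the end of the surface. By Gr\"otzsch's inequality the complement of $\Phi(\{|z|\le r_1\})$ in the range of $\Phi$ has infinite modulus. So the range is $\C$. In the usual structure $\Phi$ is a homeomorphism conformal off $E_\tau$, and hence off $\gamma_\tau$. Now apply Lemma~\ref{type}.\subqed

\begin{claim}
If $\tau$ has no infinite branch then $h_\tau$ is not a welding.
\end{claim}

\noindent\textit{Proof: } By Theorem~\ref{code} the set $E_\tau$ has $\sigma$-finite length. So does $\gamma_\tau\setminus E_\tau$, being a locally Lipschitz image of part of $\gamma$. If $h_\tau$ were a welding, Lemma~\ref{type} would give a homeomorphism of $\D$ onto $\C$ conformal off $\gamma_\tau$. By Besicovitch's theorem it would be conformal on all of $\D$. Its inverse would then contradict Liouville's theorem.\subqed

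\begin{claim}
The map $\tau\mapsto h_\tau$ is continuous.
\end{claim}

\noindent\textit{Proof: } On each $A_k$ the map $\Theta_\tau$ depends continuously on $\tau$, by Theorem~\ref{code} and Lemma~\ref{thread}. A compact subset of $\D$ meets only finitely many $A_k$, so $\tau\mapsto\Theta_\tau$ is continuous. Now apply Lemma~\ref{homeo}.\subqed

Claims 1--3 show that $\mathbf{IF}$ is a continuous preimage of the set of weldings.
\end{proof}

For uniqueness no spiral is needed. Products of two Cantor sets which are not removable were studied by Wu \cite{wu}. We use Theorem~\ref{code} instead, which also lets us keep the dimension as low as possible.

\begin{theorem}\label{unique}
The following sets are $\coana$-complete:
\begin{enumerate}
\item[(1)] the removable Jordan curves, in the space of compact subsets of $\Sph$;
\item[(2)] the removable Jordan curves of Hausdorff dimension one, in the same space;
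\item[(3)] the uniquely solvable homeomorphisms, in $\mathrm{Homeo}^+(\T)$.
\end{enumerate}
\end{theorem}

\begin{proof}
First the upper bounds. The pairs $(L,F)$, with $L$ compact and $F$ a homeomorphism of $\Sph$ conformal off $L$, form a closed set. The M\"obius maps are closed among the homeomorphisms. So the non-removable sets form an analytic set, as noted in \cite{hard}. The Jordan curves form a Borel set \cite{rn}. A compact set has dimension at most one if and only if for every $n$ it has a finite cover by open disks with $\sum d_i^{\,1+1/n}<1/n$, and this is a $G_\delta$ condition. Hence the sets in (1) and (2) are coanalytic. Every solution can be normalized, by exactly one M\"obius map, so that $f$ fixes $1$, $i$ and $-1$. The set in (3) thus consists of the $h$ over which a Borel subset of $\mathbf{Sol}$ has exactly one point. It is coanalytic by Lusin's theorem (\cite{kech} 18.11).

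Now let $A=\{1/2<|z|<2\}$. Take a radial diffeomorphism $F\in\Hom$, conformal off a compact subset of $A$, which is not a M\"obius map. Take $\varepsilon>0$ so that no M\"obius map in $\Hom$ is within $\varepsilon$ of $F$. Let $K_\tau$ be given by Theorem~\ref{code}, let $\Theta_\tau$ be its threading map for an arc of $\T$, and put $\Gamma_\tau=\Theta_\tau(\T)$. This Jordan curve depends continuously on $\tau$. It contains $K_\tau$, and $\Gamma_\tau\setminus K_\tau$ has $\sigma$-finite length. So it has dimension one.

Let $f_\tau$ and $g_\tau$ be the Riemann maps of $\D$ and $\D^*$ onto the two sides of $\Gamma_\tau$, fixing $0$ and $\infty$ respectively, with positive derivative there. By Rad\'o's theorem $f_\tau^{-1}\circ\Theta_\tau$ and $g_\tau^{-1}\circ\Theta_\tau$, as homeomorphisms of $\T$, depend continuously on $\tau$. Hence so does the welding $w_\tau=g_\tau^{-1}\circ f_\tau$.

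If $\tau$ has no infinite branch, then $\Gamma_\tau$ has $\sigma$-finite length and is removable. For any solution $(f,g)$ for $w_\tau$, the maps $f\circ f_\tau^{-1}$ and $g\circ g_\tau^{-1}$ fit together into a homeomorphism of $\Sph$ conformal off $\Gamma_\tau$. This must be a M\"obius map, so $w_\tau$ is uniquely solvable.

If $\tau$ has an infinite branch, then $F_\tau$ is conformal off $\Gamma_\tau$ and is not a M\"obius map. So $\Gamma_\tau$ is not removable, and $(F_\tau\circ f_\tau,F_\tau\circ g_\tau)$ is a solution for $w_\tau$ which does not differ from $(f_\tau,g_\tau)$ by a M\"obius map.

Thus $\Tr\setminus\mathbf{IF}$ is a continuous preimage of each of the three sets.
\end{proof}

Theorem~\ref{main} limits methods of solving the welding problem, as well as criteria for solvability.

\begin{cor}
Every coanalytic sufficient condition for being a welding misses some welding, and every coanalytic necessary condition is met by some non-welding. Further, no Borel function on $\mathrm{Homeo}^+(\T)$ assigns a solution to each welding.
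\end{cor}

\begin{proof}
The first two statements say that the set of weldings is not coanalytic. If $h\mapsto(f_h,g_h)$ were a Borel function as in the third, the weldings would form the Borel set $\{h:(h,f_h,g_h)\in\mathbf{Sol}\}$.
\end{proof}

\section*{Open Problems}

Our constructions give no control over the regularity of the homeomorphisms $h_\tau$. Every quasisymmetric homeomorphism is a welding, and we do not know how far beyond that class a Borel criterion can reach.
\begin{itemize}
\item Are the weldings $\ana$-complete among the bi-H\"older homeomorphisms? Are they among those which, together with their inverses, are absolutely continuous?
\end{itemize}

The curves $\Gamma_\tau$ have the least possible dimension, but they wind a great deal.
\begin{itemize}
\item Do the continuous functions on $[0,1]$ with removable graph form a $\coana$-complete set? What about H\"older functions of a fixed exponent?
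\end{itemize}

Call two Jordan curves equivalent if one is carried to the other by a homeomorphism of the sphere which is conformal off the first. This is an analytic equivalence relation.
\begin{itemize}
\item Is it Borel? Where does it lie under Borel reducibility?
\end{itemize}

\end{document}
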